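\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{prop}{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}\newcommand{\E}{\mathbb E}\newcommand{\PP}{\mathbb P}
\newcommand{\F}{\mathcal F}\newcommand{\B}{\mathcal B}\newcommand{\G}{\mathcal G}
\newcommand{\cP}{\mathcal P}\newcommand{\ee}{\mathbf e}
\newcommand{\eps}{\varepsilon}\newcommand{\del}{\delta}\newcommand{\lam}{\lambda}
\DeclareMathOperator{\Av}{Av}\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\st}{st}
\title[The Erd\H os similarity conjecture in high dimensions]{The Erd\H os similarity conjecture\\ fails in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We prove that for every $d\ge9$ there is an infinite set $A\subset\R^d$ such that every subset of $\R^d$ of positive Lebesgue measure contains the image of $A$ under an invertible affine map. Thus the affine form of the Erd\H os similarity conjecture is false in all these dimensions. In the plane we obtain the same conclusion with polynomial maps of degree seven in place of affine maps.
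\end{abstract}
\maketitle

\section{Definitions}
We write $\lam$ for Lebesgue measure, $\T$ for $\R/\Z$, and $[\ell]$ for $\{1,\dots,\ell\}$. For a vector or a matrix, $|\cdot|$ is the largest absolute value of an entry.

An \emph{affine copy} of $A\subset\R^d$ is a set $x+MA$ with $x\in\R^d$ and $M\in GL_d(\R)$. The set $A$ is called \emph{universal} if every measurable $E\subset\R^d$ with $\lam(E)>0$ contains an affine copy of $A$.

Finite sets are universal, by the Lebesgue density theorem. Erd\H os \cite{Er} conjectured that no infinite subset of $\R$ is universal. The definition in $\R^d$ is that of \cite{GLW}, and the corresponding conjecture is formulated by Li, Wang and Xu \cite{LWX}. We disprove it for large $d$.

\begin{thm}\label{thm:main}
For every $d\ge9$ there is an infinite compact universal set $A\subset\R^d$. Moreover, for every measurable $E\subset\R^d$ and almost every $x\in E$, there is $M\in GL_d(\R)$ with $x+MA\subset E$.
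\end{thm}

\begin{thm}\label{thm:plane}
There is an infinite compact set $A\subset[0,1]^2$ such that every measurable $E\subset\R^2$ with $\lam(E)>0$ contains $P(A)$ for some polynomial map $P\colon\R^2\to\R^2$ of degree at most $7$ which is injective on $[0,1]^2$.
\end{thm}

Boshernitzan and Chaika \cite{BC} recall the question of Erd\H os while comparing measure with category: every bounded countable set has an affine copy in every residual set. For measure, the results on affine copies have so far supported the conjecture. It holds for sequences with $a_{n+1}/a_n\to1$ (Eigen \cite{Ei} and Falconer \cite{Fa}; see \cite{LWX} for $\R^d$), for sums of three infinite sets (Bourgain \cite{Bo}), and up to a null set of dilations (Kolountzakis \cite{Ko}). It was recently proved for geometric progressions by OpenAI \cite{OA}; see \cite{IY} for an exposition and \cite{JX} for sequences whose consecutive ratios are bounded below. Burgin and Yip \cite{BY} extend several of the older results to polynomial images. The closest result in the opposite direction is due to Feng, Lai and Xiong \cite{FLX}: every set of positive measure contains a bi-Lipschitz image of a given lacunary sequence. A bi-Lipschitz map can place each point separately, whereas our maps have finitely many parameters. We refer to \cite{JLM} for a survey.

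We do not settle the original case $d=1$, the dimensions $2\le d\le8$, or the variant in which $M$ must be a multiple of an orthogonal matrix. Our sets decrease very rapidly, at a rate which comes from a compactness argument and is not explicit.

Put
\[
c_n=(1,n^{-1},\dots,n^{-7})\in\Q^8\qquad(n\ge1).
\]
Any eight of these vectors are linearly independent. Both theorems follow from the next proposition.

\begin{prop}\label{prop:main}
Let $d\ge1$ and $0<\tau\le1$. There is a sequence $1>a_1>a_2>\cdots\to0$ with the following property. Let $p_n\in\R^d$ satisfy $|p_n|\le a_n$, and let $E\subset\R^d$ be compact with $\lam(E)>0$. Then there are $\mu>0$, $x\in E$, $t\in\R^d$ and a $d\times8$ matrix $Z$, with $|t|,|Z|\le\tau$, such that
\[
x+\mu\,(p_n+a_nt+a_n^7Zc_n)\in E\qquad\text{for all }n\ge1.
\]
\end{prop}

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:plane} assuming Proposition \ref{prop:main}]
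We may assume that $E$ is compact. In both cases we take $A=\{0,p_1,p_2,\dots\}$ and $\tau=1/100$.

For Theorem \ref{thm:main} let $p_n=(a_n,a_n^7c_n,0,\dots,0)$. The matrix $M=\mu\bigl(I+(t\,|\,Z\,|\,0)\bigr)$ is invertible, and $x+MA\subset E$. The set $E'$ of all $x$ for which some $M\in GL_d(\R)$ satisfies $x+MA\subset E$ is $\sigma$-compact. Since $0\in A$, the set $E\setminus E'$ contains no affine copy of $A$, so it is null.

For Theorem \ref{thm:plane} let $p_n=(a_n,a_n/n)$ and
\[
P(u,v)=x+\mu\Bigl((u,v)+ut+\sum_{i=0}^7u^{7-i}v^iZ_i\Bigr),
\]
where $Z_0,\dots,Z_7$ are the columns of $Z$. The terms involving $t$ and $Z$ have Lipschitz constant at most $57\tau<1$ on $[0,1]^2$, so $P$ is injective there.
\end{proof}

Proposition \ref{prop:main} is proved in the next section, by choosing $(x,t,Z)$ at random in successive rounds. Round $\ell$ treats one range of scales, and steers the first $\ell$ points towards $E$. Within a round, higher order Fourier analysis replaces $E$ by a function of finitely many coordinates. If the $a_n$ are algebraically independent, these coordinates can be revealed in an order in which each point has its own delay and any eight points receive independent values. Steering then fails only when two points need it at the same moment. Since we keep the joint law of every pair of points under control, the probability of this has a bound independent of the number of points.

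The characters used in Section \ref{sec:lem} follow Szegedy \cite{Sz}, and their symbols are a version of those of Green, Tao and Ziegler \cite{GTZ}. The one deep result that we quote is the inverse theorem for the Gowers norms, in the form due to Candela and Szegedy \cite{CS}. Lemma \ref{lem:step} uses the familiar device of squaring a polynomial of low degree to exploit limited independence; compare \cite{Jo}.

\section{Proof of Proposition \ref{prop:main}}
The letter $C$ denotes constants which depend only on $d$ and $\tau$. For a dyadic $r=2^{-i}\le1$, the \emph{$r$-cells} are the half-open dyadic cubes of side $r$ in $\T^d$, and the \emph{$r$-grid} is the union of their boundaries. Let $\Av_rF$ be the function obtained by averaging $F$ over each $r$-cell, and put $\Ent F=\int F\log F$. The coordinates of $\Z^{1+\ell}$ are numbered $0,\dots,\ell$, and $\ee_n$ denotes the $n$-th unit vector.

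The following lemma describes one round. It is proved at the end of Section \ref{sec:lem}.

\begin{lem}\label{lem:round}
Let $b_1,\dots,b_\ell\in(0,1/8]$ be algebraically independent over $\Q$, let $0<\del<1/4$ and $r^+>0$. There is $r^->0$ with the following property. For every Borel $F\colon\T^d\to[0,1]$ there are a dyadic $r\in[r^-,r^+]$, a Borel set $B\subset\T^d$ and a Borel function $q\colon\T^d\times\Z^{1+\ell}\to[0,\infty)$ for which {\rm(a)} and {\rm(b)} hold. Here $\bar F=\Av_rF$ and $Q=\sum_vq(\cdot,v)$.

{\rm(a)} We have $\bar F>0$ outside $B$, and
\[
\int_B\bar F\le C\del,\qquad Q\le1,\qquad\int Q\le\Ent F-\Ent\bar F+\del.
\]

{\rm(b)} Let $y_1,\dots,y_\ell\notin B$. Let $(u,U)$ be uniformly distributed on the cube $[0,\del r]^d\times[0,\del r]^{d\times8}$, and put
\[
y_n'=y_n+u+b_nUc_n,\qquad\phi_n=F(y_n')/\bar F(y_n)\quad(n\le\ell),\qquad\phi_{\ell+1}=1.
\]
Then there is a Borel function $w=w(u,U)\ge0$ such that
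\begin{gather}
\E\bigl[w\bigm|u,(Uc_n)_{n\in S}\bigr]\le\prod_{n\in S}\phi_n\qquad\text{for all }S\subset[\ell+1],\ \#S\le2,\label{eq:dom}\\
\E w\ge1-\del-500\sum_{n<m\le\ell}\ \sum_{k\in\Z^{1+\ell}}\frac{q(y_n,k-\ee_n)\,q(y_m,k-\ee_m)}{\bar F(y_n)\,\bar F(y_m)}.\label{eq:mass}
\end{gather}
\end{lem}

The next lemma bounds the loss in \eqref{eq:mass} independently of $\ell$.

\begin{lem}\label{lem:coll}
Let $1/(24d)\ge a_1\ge\dots\ge a_\ell>0$, let $q\ge0$ be Borel on $\T^d\times\Z^{1+\ell}$, and let $Q=\sum_vq(\cdot,v)$ be bounded. Then
\[
\sum_{n<m\le\ell}a_n^{-d}\iint_{|y-y'|\le6a_n}\sum_kq(y,k-\ee_n)\,q(y',k-\ee_m)\,dy\,dy'\le C\int Q^2.
\]
\end{lem}
\begin{proof}
Choose dyadic $l_n\in[12da_n,24da_n)$, and translate all dyadic cells by one uniformly random element of $\T^d$. Two points at distance at most $6a_n$ then share an $l_n$-cell with probability at least $1/2$. So it suffices to bound, for each fixed translation,
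\[
\Sigma=\sum_{n<m\le\ell}\int\sum_k\sigma_n(y,k-\ee_n)\,\sigma_n(y,k-\ee_m)\,dy,
\]
where $\sigma_n$ is the average of $q$ over the translated $l_n$-cells. With $\sigma_{\ell+1}=q$, the $\sigma_n$ form a martingale.

For $J\subset[\ell]$ and a summable $\sigma\colon\Z^{1+\ell}\to[0,\infty)$, let $N_J(\sigma)$ be the sum of $\sigma(v)\sigma(v')$ over the pairs $(v,v')$ which agree in all coordinates from $J$. This is a sum of squares of linear forms, so it is convex in $\sigma$. Put $J_n=J\cap\{n,\dots,\ell\}$. By Jensen's inequality $\int N_{J_{n+1}}(\sigma_n)\le\int N_{J_{n+1}}(\sigma_{n+1})$, whence
\[
\sum_{n\le\ell}\int\bigl(N_{J_{n+1}}(\sigma_n)-N_{J_n}(\sigma_n)\bigr)\le\int N_\emptyset(q)=\int Q^2.
\]
If $n<m$, $n\in J$ and $m\notin J$, then the pair $(k-\ee_n,k-\ee_m)$ is counted in $N_{J_{n+1}}$ but not in $N_{J_n}$. Different $(k,m)$ give different pairs. Averaging over all $J\subset[\ell]$ gives $\Sigma\le4\int Q^2$.
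\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:main} assuming Lemma \ref{lem:round}]
\emph{The sequence.} Let $\eps>0$ be small in terms of $d$ and $\tau$. Put $\del_\ell=4^{-\ell}\eps$ and $r_0^-=\eps$. Inductively, choose any
\[
0<a_\ell\le\del_\ell\,r^-_{\ell-1}
\]
which is transcendental over $\Q(a_1,\dots,a_{\ell-1})$. Then let $r_\ell^-\le a_\ell$ be given by Lemma \ref{lem:round} for $b_n=a_n^7$, $\del=\del_\ell$ and $r^+=a_\ell$. Note that $a_{\ell+1}\le a_\ell/2$.

Put
\[
y_n=x+p_n+a_nt+a_n^7Zc_n,\qquad y_\infty=x,\qquad a_\infty=0.
\]
When $|t|,|Z|\le\tau$ we have $|y_n-x|\le3a_n$. By the density theorem, after rescaling and shrinking $E$ we may assume that $E$ is a compact subset of $(3a_1,1-3a_1)^d$ with $\lam(E)>1-\eps$. We regard $E$ as a subset of $\T^d$. It is enough to find, for each $N$, parameters $x\in\T^d$ and $|t|,|Z|\le\tau$ with $y_1,\dots,y_N\in E$. Indeed, a limit point of these parameters gives $y_n\in E$ for all $n$, hence $x\in E$, and the configuration lifts to the unit cube.

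Fix $N$ and let $F_{N+1}=1_E$. For $\ell=N,\dots,1$, apply Lemma \ref{lem:round} to $F_{\ell+1}$. This gives $r_\ell,B_\ell,q_\ell,Q_\ell$, and we put $F_\ell=\Av_{r_\ell}F_{\ell+1}$. Since $r_1>\dots>r_N$, the $F_\ell$ form a martingale. By (a),
\begin{equation}\label{eq:entropy}
\sum_\ell\int Q_\ell\le\eps-\Ent F_1\le\eps+\int(1-F_1)\le2\eps.
\end{equation}
Let $D_\ell=\{\min_{j\le\ell}F_j<1/2\}$ and $D_0=\emptyset$. Each $D_\ell$ is a union of $r_\ell$-cells, and $\lam(D_N)\le2\eps$ by Doob's inequality.

\smallskip
\emph{The process.} Start with $Z=0$ and with $(x,t)$ uniform on $\T^d\times[0,\tau/2]^d$. Round $\ell=1,\dots,N$ consists of the following steps, any of which may kill the process.
\begin{enumerate}
\item Kill if $x\in D_\ell$ or $y_\ell\in D_\ell$.
\item Kill if $x$ is within $3\del_\ell r_\ell$ of the $r_\ell$-grid, or if $y_n\in B_\ell$ for some $n\le\ell$.
\item Take $w$ from Lemma \ref{lem:round} for the current points $y_1,\dots,y_\ell$. By \eqref{eq:dom} with $S=\emptyset$ we have $\E w\le1$. Sample $(u,U)$ with density $w$, killing with the remaining probability, and add $(u,U)$ to $(x,Z)$.
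\item If $\ell<N$, put $s_\ell=\del_\ell r_{\ell+1}$. Kill if some $y_n$, $n\le\ell$, is within $2s_\ell$ of the $r_{\ell+1}$-grid. Otherwise add to $(x,t)$ an independent uniform element of $[0,s_\ell]^{2d}$.
\end{enumerate}
The function $w$ can be chosen to depend measurably on $(y_1,\dots,y_\ell)$, by the Jankov--von Neumann selection theorem. Throughout, $|t|,|Z|\le\tau/2+\eps\le\tau$.

We attach a weight $\varphi_n\le2$ to each $n\in[N]\cup\{\infty\}$. Initially $\varphi_n=1$. After step (1) of round $n$ we put $\varphi_n=2F_n$. After step (3) of each round $\ell\ge n$ we put $\varphi_n=2F_{\ell+1}$. By \eqref{eq:dom} with $S=\{n\}$, almost surely $\varphi_n(y_n)>0$ while the process is alive. Hence, almost surely, a process which survives all $N$ rounds has $y_1,\dots,y_N\in E$. We must show that survival has positive probability.

\smallskip
\emph{Pairs of points.} We claim that for all $n<m$ in $[N]\cup\{\infty\}$ and all Borel $g\ge0$,
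\begin{equation}\label{eq:pair}
\E\Bigl[1_{\rm alive}\,\frac{g(y_n,y_m)}{\varphi_n(y_n)\,\varphi_m(y_m)}\Bigr]\le Ca_n^{-d}\iint g
\end{equation}
at the start of every round and after steps (1) and (2). If $n\le\ell$ and $m=\infty$, it also holds after step (3) of round $\ell$.

Initially this is true, because $y_m$ is uniform given $t$, and $y_n-y_m$ has density at most $(\tau a_n/4)^{-d}$. Killing decreases the left side. So does the change of weight after step (1), since $2F_\ell(y_\ell)\ge1$ for survivors.

In step (3) let $S=\{n,m\}\cap[\ell+1]$. For $i\in\{n,m\}$ write the displacement of $y_i$ as $\Delta_i+\Delta_i'$, where
\[
(\Delta_i,\Delta_i')=(u+a_i^7Uc_i,\,0)\ \text{ if }i\in S,\qquad(\Delta_i,\Delta_i')=(u,\,a_i^7Uc_i)\ \text{ otherwise},
\]
and $\Delta_\infty'=0$. The step multiplies $\varphi_i(y_i)$ by $\phi_i$ if $i\in S$, and leaves it equal to $1$ otherwise. By \eqref{eq:dom}, the law of $(\Delta_n,\Delta_m)$ under $w/\prod_{i\in S}\phi_i$ is at most its law under the uniform measure. The latter is a probability measure which does not depend on the current state. Hence \eqref{eq:pair} holds, with the new weights and the same constant, when the argument of $g$ is $(y_n+\Delta_n,y_m+\Delta_m)$.

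Step (4) absorbs the errors $\Delta_i'$. They vanish unless $i\ge\ell+2$, in which case $a_i\le\min(\del_\ell,s_\ell)$. So $|\Delta_i'|\le\del_\ell s_\ell a_n/4$ for $i=n,m$. Therefore we can write $\Delta_i'=\tilde x+a_i\tilde t$ for both $i=n,m$, with $|\tilde x|,|\tilde t|\le\del_\ell s_\ell$. The uniform law on $(\tilde x,\tilde t)+[0,s_\ell]^{2d}$ is at most $(1+2\del_\ell)^{2d}$ times the uniform law on the fixed cube $[-\del_\ell s_\ell,(1+\del_\ell)s_\ell]^{2d}$. Also, step (4) does not change the values $\varphi_i(y_i)$ of survivors. Thus \eqref{eq:pair} holds at the end of the round, with the constant multiplied by $(1+2\del_\ell)^{2d}$. The product of these factors is bounded, which proves the claim.

\smallskip
\emph{The probability of being killed.} Apply \eqref{eq:pair} to the pairs $(n,\infty)$, and recall that $|y_n-x|\le3a_n$. For every Borel set $D$ we get, at the same moments,
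\[
\PP(\text{alive},\ y_n\in D)\le C\int_D\varphi_n,\qquad\PP(\text{alive},\ x\in D)\le C\lam(D).
\]

After step (2) of round $\ell$, the point $x$ moves by at most $2\del_\ell r_\ell$ during that round, and $|y_{\ell+1}-x|\le\del_\ell r_\ell$. So survivors begin round $\ell+1$ with $x,y_{\ell+1}\notin D_\ell$. Hence step (1) of round $\ell$ kills with probability at most $C\lam(D_\ell\setminus D_{\ell-1})$. Steps (2) and (4) kill with probability at most $C\ell\del_\ell$, using (a) for $B_\ell$. By \eqref{eq:mass}, \eqref{eq:pair} and Lemma \ref{lem:coll}, step (3) kills with probability at most
\[
\del_\ell+C\int Q_\ell^2\le\del_\ell+C\int Q_\ell.
\]
Summing over $\ell$ and using \eqref{eq:entropy}, we find that the process is killed with probability at most $C\eps<1$.
\end{proof}

\section{Proof of Lemma \ref{lem:round}}\label{sec:lem}
We begin with an elementary lemma on steering several random variables at once.

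\begin{lem}\label{lem:step}
Let $\psi_1,\dots,\psi_\ell\ge0$ be random variables, any eight of which are independent, with $\E\psi_n^2=1$. Put $\eta_n=1-(\E\psi_n)^2$ and $\kappa=\sum_{n<m}\eta_n\eta_m$. There is a Borel function $\rho\ge0$ of the $\psi_n$ and their means such that $\E\rho\ge1-500\kappa$ and
\[
\E[\rho\mid\G]\le\prod_{n\in S}\psi_n^2
\]
whenever $\#S\le2$, the $\psi_n$ with $n\in S$ are $\G$-measurable, and any six of the remaining $\psi_n$ are independent of each other and of $\G$.
\end{lem}
\begin{proof}
If $\kappa>1$, take $\rho=0$. Otherwise $(\sum\eta_n)^2\le\sum\eta_n+2$, so $\sum\eta_n\le2$. By adding two variables equal to $1$, we may assume that $S=\{n,m\}$ has two elements. Put $\alpha_i=\E\psi_i$ and $\zeta_i=\psi_i-\alpha_i$, so that $\E\zeta_i^2=\eta_i$ and $\alpha_i^2=1-\eta_i$. Define
\[
\Psi=\sum_{\#T\le3}\ \prod_{i\in T}\zeta_i\prod_{i\notin T}\alpha_i.
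\]
The terms are orthogonal. Thus $\E\Psi^2$ is the probability of at most three successes in independent trials with success probabilities $\eta_i$. Two or more successes have probability at most $\kappa$, so $1-\kappa\le\E\Psi^2\le1$.

Group the terms of $\Psi$ according to $T'=T\setminus S$. The coefficient of $\prod_{T'}\zeta_i\prod_{(T'\cup S)^c}\alpha_i$ is $\psi_n\psi_m$ if $\#T'\le1$. It is $\alpha_m\psi_n+\alpha_n\psi_m-\alpha_n\alpha_m$ if $\#T'=2$, and $\alpha_n\alpha_m$ if $\#T'=3$. The groups are orthogonal conditionally on $\G$, so
\[
\E[\Psi^2\mid\G]\le\psi_n^2\psi_m^2+2\kappa(1+\psi_n^2+\psi_m^2).
\]
Call $i$ \emph{low} if $\psi_i<1/2$. This has probability at most $4\E(\psi_i-1)^2\le8\eta_i$. The last display gives
\begin{equation}\label{eq:cases}
\E[\Psi^2\mid\G]\le\begin{cases}(1+48\kappa)\psi_n^2\psi_m^2&\text{if neither }n\text{ nor }m\text{ is low},\\(\psi_n^2+12\kappa)\psi_m^2&\text{if }n\text{ is low and }m\text{ is not},\\4&\text{if both are low}.\end{cases}
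\end{equation}
With the convention $0/0=0$, put
\[
\rho=\frac{\Psi^2}{1+48\kappa}\cdot1_{\{\text{at most one index is low}\}}\cdot\prod_{i\text{ low}}\frac{\psi_i^2}{\psi_i^2+12\kappa}.
\]
The upper bound follows from \eqref{eq:cases}. The denominator $1+48\kappa$ removes mass at most $48\kappa$. By the third case of \eqref{eq:cases}, the indicator removes at most $256\kappa$. By the second case, with $m$ one of the added variables, the product removes at most $12\kappa\sum8\eta_i\le192\kappa$.
\end{proof}

\subsection*{Nilspaces}
A compact nilspace is a compact metric space $Y$ with closed sets of \emph{$k$-cubes} in $Y^{\{0,1\}^k}$, subject to axioms for which we refer to \cite{AS,C1,C2}. A \emph{morphism} $\T^d\to Y$ is a continuous map which sends every parallelepiped $(y+\omega\cdot h)_{\omega\in\{0,1\}^k}$ to a cube. A $0$-step nilspace is a point, a $j$-step nilspace is also $(j+1)$-step, and a finite product of $j$-step nilspaces is $j$-step. We need the following facts about $j$-step compact nilspaces $Y$, $j\ge1$.
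\begin{enumerate}
\item[(N1)] The last vertex of a $(j+1)$-cube is a continuous function of the other vertices.
\item[(N2)] A compact metrizable abelian group $K$ acts freely and continuously on $Y$. The quotient $\bar Y$ is a $(j-1)$-step compact nilspace, and the quotient map sends cubes to cubes. Two $(j+1)$-cubes with the same image in $\bar Y$ differ by a family $(z_\omega)$ in $K$ with $\sum_\omega(-1)^{|\omega|}z_\omega=0$, where $|\omega|=\sum_i\omega_i$. See \cite[Theorem 3.2.19]{C1} and \cite[\S2.1]{C2}.
\item[(N3)] For every $\gamma\in(0,1]$ there are a finite list of such spaces $Y$ and a constant $L$ with the following property. If $g\colon\T^d\to\mathbb C$ is Borel, $|g|\le1$ and $\|g\|_{U^{j+1}}\ge\gamma$, then $|\int g\,\overline{\Phi\circ\varphi}|\ge\gamma^{2^{j+1}}/2$ for some morphism $\varphi$ into a space from the list and some $L$-Lipschitz $\Phi$ with $|\Phi|\le1$. This is the inverse theorem \cite[Theorem 1.6]{CS}.
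\end{enumerate}

\subsection*{Ultrapowers}
Fix a non-principal ultrafilter on $\mathbb N$. All limits below are taken along it. Let $X$ be the ultrapower of $\T^d$, and $V$ the group of finite points of the ultrapower of $\R^d$. We equip $X$, $V$ and the powers of $V$ with their Loeb measures, and write $\st$ for the standard part. A \emph{limit function} is the limit of a uniformly bounded sequence of Borel functions. Every bounded Loeb measurable function agrees almost everywhere with a limit function, and Fubini's theorem holds for Loeb measures; see \cite[\S2]{CS} and the references there.

A \emph{limit morphism of step $j$} is the limit $\pi\colon X\to Y$ of a sequence of morphisms into a fixed $j$-step compact nilspace. It sends all parallelepipeds in $X$ to cubes. Let $\F_0$ be the $\sigma$-algebra on $X$ generated by $\st$. For $j\ge1$ let $\F_j$ be generated by the limit morphisms of step $j$. Then $\F_0\subset\F_1\subset\cdots$.

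Write the points of $V^j$ as $h=(h_1,\dots,h_j)$. Let $\B_j$ be the $\sigma$-algebra on $V^j$ generated by $\st h$, by the null sets, and by the limit functions which omit (that is, do not depend on) at least one $h_i$. It is invariant under translations and under the dilations $h_i\mapsto\beta h_i$, $\beta\in\R\setminus\{0\}$. We abbreviate $h_*=h_2+\dots+h_j$.

\begin{lem}\label{lem:box}
Let $j\ge1$, $y\in X$, and let $g$ be a bounded measurable function on $X$.

{\rm(i)} If $g$ is $\F_{j-1}$-measurable and $\beta\in\R$, then $g(y+\beta h_1+h_*)$ is $\B_j$-measurable.

{\rm(ii)} If $\E[g\mid\F_{j-1}]=0$ and $\beta_1,\dots,\beta_j\in\R\setminus\{0\}$, then $\E[g(y+\sum\beta_ih_i)\mid\B_j]=0$.
\end{lem}
\begin{proof}
For $j=1$ both statements follow from the definitions. Let $j\ge2$.

For (i), let $\pi$ be a limit morphism of step $j-1$. By (N1), $\pi(y+\beta h_1+h_*)$ is a continuous function of the values of $\pi$ at the other vertices of the parallelepiped with base $y$ and edges $\beta h_1,h_2,\dots,h_j$. Each of these vertices omits some $h_i$.

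For (ii), we may assume that $\beta_i=1$ and $g=\lim g_\nu$. Then $\lim\|g_\nu\|_{U^j}=0$. Otherwise (N3) and the Arzel\`a--Ascoli theorem would make $g$ correlate with a continuous function of a limit morphism of step $j-1$. It suffices to integrate $g(y+\sum h_i)$ over a product of unit cubes against $\prod_iG_i$, where $G_i$ is a limit function omitting $h_i$ and $|G_i|\le1$. (A function of a single $\st h_i$ can be absorbed into these factors.) After $j$ applications of the Cauchy--Schwarz inequality, the integral is bounded by $\lim\|g_\nu\|_{U^j}$.
\end{proof}

\subsection*{Characters and symbols}
Put $e(z)=\exp(2\pi iz)$. A \emph{$j$-character} is an $\F_j$-measurable map $\chi\colon X\to\T$ for which there are a limit morphism $\pi$ of step $j-1$ and a Borel function $D$ such that
\begin{equation}\label{eq:char}
\sum_{\omega\in\{0,1\}^{j+1}}(-1)^{|\omega|}\chi(y_\omega)=D\bigl((\pi(y_\omega))_\omega\bigr)
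\end{equation}
for every $(j+1)$-dimensional parallelepiped $(y_\omega)$ in $X$. The $j$-characters form a group.

Together with $\F_{j-1}$, they generate $\F_j$. To see this, let $\pi'\colon X\to Y$ be a limit morphism of step $j$. A Borel section of $Y\to\bar Y$ identifies $Y$ with $\bar Y\times K$. Let $z\colon Y\to K$ be the second coordinate. By (N2), the alternating sum of $z$ over a $(j+1)$-cube is a Borel function of the image of the cube in $\bar Y$. So $\alpha\circ z\circ\pi'$ is a $j$-character for every continuous homomorphism $\alpha\colon K\to\T$, and these maps determine $z\circ\pi'$.

Let $\mathcal U_j$ be the group of measurable maps $V^j\to\T$, modulo the $\B_j$-measurable ones. The \emph{symbol} $[\chi]\in\mathcal U_j$ of a $j$-character $\chi$ is the class of $\chi(h_1+h_*)$. For $\beta\in\R$, let $\beta[\chi]$ be the class of $\chi(\beta h_1+h_*)$.

\begin{lem}\label{lem:symbol}
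{\rm(i)} The elements $\beta[\chi]$ generate a real vector space, whose scalar multiplication agrees with this notation.

{\rm(ii)} If $\chi_n$ are $j$-characters, $y_n\in X$ and $\sum_n\beta_n[\chi_n]\ne0$, then
\[
\E\Bigl[e\Bigl(\sum_n\chi_n(y_n+\beta_nh_1+h_*)\Bigr)\Bigm|\B_j\Bigr]=0.
\]

{\rm(iii)} If $[\chi]\ne0$, then $\E[e(\chi)\mid\F_{j-1}]=0$. If $[\chi]=0$, then $e(\chi)$ agrees almost everywhere with an $\F_{j-1}$-measurable function.
\end{lem}
\begin{proof}
Apply \eqref{eq:char} to the parallelepiped with base $0$ and edges $k,\beta h_1,h_2,\dots,h_j$, where $k$ is either a constant $y\in X$ or $\beta'h_1$. The right side is $\B_j$-measurable by Lemma \ref{lem:box}(i). So are the terms on the left which omit one of $h_2,\dots,h_j$. Hence, in $\mathcal U_j$,
\[
\chi(k+\beta h_1+h_*)-\chi(k+h_*)-\chi(\beta h_1+h_*)+\chi(h_*)=0.
\]
Terms which omit $h_1$ also vanish in $\mathcal U_j$. The choice $k=y$ therefore shows that
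\begin{equation}\label{eq:shift}
\chi(y+\beta h_1+h_*)\ \text{ has class }\ \beta[\chi]\ \text{ for every }y\in X.
\end{equation}
The choice $k=\beta'h_1$ gives $(\beta+\beta')[\chi]=\beta[\chi]+\beta'[\chi]$. For $\beta\neq0$, the dilation $h_1\mapsto\beta h_1$ induces an automorphism of $\mathcal U_j$ which sends $\beta'[\chi]$ to $(\beta\beta')[\chi]$. This proves (i).

Let $\Theta$ be the exponential in (ii). By \eqref{eq:shift}, the function $\Theta(h+h')/\Theta(h)$ of $h$ is $\B_j$-measurable for every $h'\in V^j$. So $\E[\Theta\mid\B_j]/\Theta$ is invariant, almost everywhere, under each translation. By Fubini's theorem it is almost everywhere constant. If the constant were nonzero, $\Theta$ would be $\B_j$-measurable, and \eqref{eq:shift} would give $\sum\beta_n[\chi_n]=0$.

Finally, Lemma \ref{lem:box} gives $\E[e(\chi(h_1+h_*))\mid\B_j]=\E[e(\chi)\mid\F_{j-1}](h_1+h_*)$. Together with (ii), this proves (iii).
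\end{proof}

\begin{lem}\label{lem:approx}
Let $g\in L^\infty(\F_\ell)$ and $\gamma>0$. There are finitely generated groups $\Lambda_j$ of $j$-characters, $1\le j\le\ell$, on each of which $\chi\mapsto[\chi]$ is injective, such that $g$ is at $L^2$-distance less than $\gamma$ from a Borel function of $\st y$ and of the values $\chi(y)$, $\chi\in\bigcup_j\Lambda_j$.
\end{lem}
\begin{proof}
We prove this for finitely many functions $g$ at once, by induction on $\ell$. The case $\ell=0$ is trivial. Approximate each $g$ by a finite sum $\sum g_\chi e(\chi)$, where the $\chi$ are $\ell$-characters and $g_\chi\in L^\infty(\F_{\ell-1})$. The symbols which occur generate a free abelian group, since they lie in a vector space. Lift a basis of this group to $\ell$-characters, and let $\Lambda_\ell$ be the group generated by the lifts. Each $\chi$ differs from an element of $\Lambda_\ell$ by a character with symbol zero. By Lemma \ref{lem:symbol}(iii) we can absorb the difference into $g_\chi$. Now apply the induction hypothesis to the functions $g_\chi$.
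\end{proof}

\subsection*{The order of the coordinates}
Fix $b_1,\dots,b_\ell$ as in Lemma \ref{lem:round}, and groups $\Lambda_j$ as in Lemma \ref{lem:approx}. Order $\Z^{1+\ell}$ lexicographically, with coordinate $0$ the most significant.

Consider the span of the symbols of $\Lambda_j$ over the field $\Q(b_1,\dots,b_\ell)$. Clearing denominators, choose a basis in which the coordinates of these symbols are polynomials in $b_1,\dots,b_\ell$ with rational coefficients. By algebraic independence the polynomials are unique. For $0\ne\chi\in\Lambda_j$ put
\[
\deg\chi=(j,v_1,\dots,v_\ell),
\]
where $b_1^{v_1}\cdots b_\ell^{v_\ell}$ is the largest monomial occurring in a coordinate of $[\chi]$. Put $\deg0=-\infty$. Only finitely many degrees occur. The sets $\{\chi\in\Lambda_j:\deg\chi\le v\}$ form a chain of subgroups, and passing to leading coefficients shows that the successive quotients are torsion-free. Choose a basis of each $\Lambda_j$ adapted to this chain.

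Let $\theta_v$ be the tuple of basis elements of degree $v$, which may be empty, and let $\theta=(\theta_v)_v$. This is a map from $X$ to a finite-dimensional torus. The degree of a nonzero element of $\Lambda_j$ is the largest $v$ such that its expansion involves an entry of $\theta_v$. By Lemma \ref{lem:symbol}(iii), $\theta$ is Haar distributed and independent of $\F_0$.

Now fix $y_1,\dots,y_\ell\in X$ and a real $s>0$. Let $H$ be the Loeb probability space of pairs $(u,U)$ whose standard part lies in $[0,s]^d\times[0,s]^{d\times8}$. Put $y_n'=y_n+u+b_nUc_n$. We think of $\theta_v(y_n')$ as being revealed at time $v+\ee_n$. Accordingly, for $k\in\Z^{1+\ell}$, let $\cP_k$ be the $\sigma$-algebra generated by the $\theta_v(y_n')$ with $v+\ee_n<k$. For $S\subset[\ell+1]$ let $\G_S$ be generated by the limit functions of $u$ and $(Uc_n)_{n\in S}$.

\begin{lem}\label{lem:indep}
Let $S\subset[\ell+1]$ and $\#S\le2$.

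{\rm(i)} Let $T\subset[\ell]\setminus S$ and $\#S+\#T\le8$. For every $k$, the variables $\theta_{k-\ee_n}(y_n')$, $n\in T$, are Haar distributed and are independent of each other and of $\cP_k\vee\G_S$.

{\rm(ii)} Let $g_1,\dots,g_\ell\in L^\infty(X)$, and suppose that $\E[g_l\mid\F_\ell]=0$ for some $l\in[\ell]\setminus S$. Then $\E[\prod_ng_n(y_n')\mid\G_S]=0$.
\end{lem}
\begin{proof}
We use the following remark. Extend a bounded function $\Theta$ on $H$ by zero, and let $L$ be a real linear map from $(\R^d)^j$ to the space of pairs $(u,U)$. By translation invariance and Fubini's theorem, $\E\Theta=0$ provided that, for every $(u,U)$, the function $h\mapsto\Theta((u,U)+Lh)$ has conditional expectation zero with respect to $\B_j$. The indicator of $H$ contributes only a function of $\st h$.

(i) Let $j$ be the $0$-th coordinate of $k$; we may assume $1\le j\le\ell$. By Fourier expansion it suffices to show that $\E\Theta=0$ for
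\[
\Theta=G\cdot\prod_ng_n(y_n')\cdot e\Bigl(\sum_n\chi_n(y_n')\Bigr).
\]
Here $G$ is a limit function of $u$ and $(Uc_n)_{n\in S}$, the $g_n$ are bounded and $\F_{j-1}$-measurable, and the $\chi_n\in\Lambda_j$ satisfy $\deg\chi_n+\ee_n\le k$. Equality holds for some index $n_0\in T$, and for no index outside $T$.

Choose $z\in\Q^8$ orthogonal to $c_n$ for all $n\in(S\cup T)\setminus\{n_0\}$, but not to $c_{n_0}$. Put $\beta_n=b_n\,(z\cdot c_n)$. The monomial with exponents $(k_1,\dots,k_\ell)$ occurs in $\beta_{n_0}[\chi_{n_0}]$ and in no other $\beta_n[\chi_n]$. Hence $\sum\beta_n[\chi_n]\ne0$. Take $Lh=(h_*,h_1z^{\mathsf T})$, which moves $y_n'$ by $\beta_nh_1+h_*$. The factor $G$ then omits $h_1$, and the factors $g_n$ are $\B_j$-measurable by Lemma \ref{lem:box}(i). Lemma \ref{lem:symbol}(ii) completes the proof.

(ii) Let $\Theta=G\prod_ng_n(y_n')$, with $G$ as above and the $g_n$ limit functions. Choose $z_1,\dots,z_{\ell+1}\in\R^8$, none of them orthogonal to $c_l$, such that $z_n\perp c_n$ for $n\in[\ell]\setminus\{l\}$ and $z_{\ell+1}\perp c_n$ for all $n\in S$. Take $j=\ell+1$ and $Lh=(0,\sum h_iz_i^{\mathsf T})$. Every factor other than $g_l$ omits some $h_i$, so Lemma \ref{lem:box}(ii) applies.
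\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:round}]
Suppose that for every $\nu\in\mathbb N$ the conclusion with $r^-=1/\nu$ fails for some function $F_\nu$. Put $f=\lim F_\nu$ and $f_\ell=\E[f\mid\F_\ell]$. Let $\gamma>0$ be small in terms of $\del,\ell,d$.

\smallskip
\emph{The choice of $r$, $B$ and $q$.} Apply Lemma \ref{lem:approx} to $f_\ell$, and form $\theta$ as above. Let $f'$ be the conditional expectation of $f$ given $\theta$ and the $r$-cell. For a sufficiently small dyadic $r\le r^+$, which we now fix, we have $\|f'-f_\ell\|_2\le\gamma$. On a cell $I$ we can write $f'=\Phi_I(\theta)$, where $\Phi_I$ is a Borel function on the torus with values in $[0,1]$. Its Haar integral is the value on $I$ of $\bar f=\lim\Av_rF_\nu$.

Let $\Phi_{I,v}$ be the average of $\Phi_I$ over the coordinates $\theta_{v'}$ with $v'>v$, and $\Phi^-_{I,v}$ its average over those with $v'\ge v$. Put
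\[
\psi_{I,v}=\bigl(\Phi_{I,v}/\Phi_{I,v}^-\bigr)^{1/2},\qquad\eta_{I,v}=1-\Bigl(\int\psi_{I,v}\,d\theta_v\Bigr)^2,
\]
with $\psi_{I,v}=1$ where $\Phi^-_{I,v}=0$. For $y\in I$ define
\[
q(y,v)=\int\Phi^-_{I,v}\,\eta_{I,v}\,d\theta.
\]
This vanishes for all but finitely many $v$. If $\psi\ge0$ and $\int\psi^2=1$, then Jensen's inequality gives $\int\psi^2\log\psi^2\ge-2\log\int\psi\ge1-(\int\psi)^2$. Summing over $v$, we obtain on $I$
\[
Q\le\int\Phi_I\log\Phi_I\,d\theta-\bar f\log\bar f\le1.
\]
Hence $\int Q\le\Ent f'-\Ent\bar f\le\Ent f-\Ent\bar f$.

Let $B$ consist of the points within $2\del r$ of the $r$-grid, the cells on which $\bar f\le\del$, and the cells on which the average of $|f'-f_\ell|$ exceeds $\sqrt\gamma$. Then $\int_B\bar f\le4d\del+\del+\sqrt\gamma$. It follows that (a) holds for $F_\nu$, with these $r,B,q$, for all $\nu$ in a set belonging to the ultrafilter.

For such $\nu\ge1/r$, statement (b) must fail for some points $y_{1,\nu},\dots,y_{\ell,\nu}\notin B$. These sequences define points $y_1,\dots,y_\ell\in X$, lying in cells $I_1,\dots,I_\ell$. Form $H$ with $s=\del r$. Since $|y_n'-y_n|\le2\del r$, almost surely $y_n'$ lies in $I_n$, and its law has density at most $(\del r)^{-d}$. Write
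\[
R=500\sum_{n<m}\sum_k\frac{q(y_n,k-\ee_n)\,q(y_m,k-\ee_m)}{\bar f(y_n)\,\bar f(y_m)}.
\]

\smallskip
\emph{A weight for $f'$.} Put $\psi_{n,k}=\psi_{I_n,k-\ee_n}(\theta(y_n'))$, and define $\eta_{n,k}$ and $\Phi^-_{n,k}$ in the same way. By Lemma \ref{lem:indep}(i), we may apply Lemma \ref{lem:step} to $\psi_{1,k},\dots,\psi_{\ell,k}$ conditionally on $\cP_k$. This gives $\rho_k\ge0$, a Borel function of the coordinates revealed up to and including time $k$. For all $S\subset[\ell+1]$ with $\#S\le2$, writing $S'=S\cap[\ell]$, we have
\[
\E[\rho_k\mid\cP_k\vee\G_S]\le\prod_{n\in S'}\psi_{n,k}^2,\qquad\E[\rho_k\mid\cP_k]\ge1-500\sum_{n<m}\eta_{n,k}\eta_{m,k}.
\]
All but finitely many $\rho_k$ equal $1$. Put $W_k=\prod_{k'<k}\rho_{k'}$ and $W=\prod_k\rho_k$. The variables $\psi_{n,k}$ with $n\in S'$ are $\G_S$-measurable. So, removing the factors $\rho_{k'}$ one at a time from the last, we get
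\begin{equation}\label{eq:W}
\E[W_k\mid\G_S]\le\prod_{n\in S'}\frac{\Phi^-_{n,k}}{\bar f(y_n)},\qquad\E[W\mid\G_S]\le\prod_{n\in S'}\frac{f'(y_n')}{\bar f(y_n)}.
\end{equation}
For $n\neq m$, Lemma \ref{lem:indep}(i) with $T=\{n,m\}$ shows that $\theta(y_n')$ and $\theta(y_m')$ are independent and Haar distributed. Using \eqref{eq:W} with $S=\{n,m\}$, we conclude that
\[
\E W\ge1-500\sum_k\sum_{n<m}\E[W_k\,\eta_{n,k}\,\eta_{m,k}]\ge1-R.
\]
Truncating $W$ at a large constant, we obtain a bounded Borel function $W'\le W$ of $\theta(y_1'),\dots,\theta(y_\ell')$ with $\E W'\ge1-R-\del/4$.

\smallskip
\emph{A weight for $f$.} Put
\[
g=\frac f{\max(f_\ell,f')+\gamma},\qquad\bar g=\E[g\mid\F_\ell]=\frac{f_\ell}{\max(f_\ell,f')+\gamma}\le1,\qquad w=W'\prod_{n\le\ell}g(y_n').
\]
The function $W'$ is an $L^1$-limit of sums of products of bounded $\F_\ell$-measurable functions of the individual points $y_n'$. By Lemma \ref{lem:indep}(ii), in $\E[w\mid\G_S]$ we may therefore replace $g(y_n')$ by $\bar g(y_n')$ for every $n\notin S$. Since $\bar g\le1$ and $gf'\le f$, \eqref{eq:W} gives
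\begin{equation}\label{eq:limdom}
\E[w\mid\G_S]\le\prod_{n\in S'}\frac{f(y_n')}{\bar f(y_n)}.
\end{equation}
The same replacement with $S=\emptyset$ gives $\E w\ge\E W'-\sum_n\E[W'(1-\bar g(y_n'))]$. We have $f'(1-\bar g)\le|f'-f_\ell|+\gamma$. By \eqref{eq:W} with $S=\{n\}$ and the definition of $B$, each term of the last sum is at most $\del^{-1}(\del^{-d}\sqrt\gamma+\gamma)$. Since $\gamma$ is small,
\begin{equation}\label{eq:limmass}
\E w\ge1-R-\del/2.
\end{equation}

\smallskip
\emph{Return to $F_\nu$.} Write $w=\lim w_\nu$ almost everywhere, where the $w_\nu\ge0$ are uniformly bounded Borel functions on the cube. Put $w_{\nu,S}=\E[w_\nu\mid u,(Uc_n)_{n\in S}]$, so that $\lim w_{\nu,S}=\E[w\mid\G_S]$. Let $\phi_{\nu,S}$ be the right side of \eqref{eq:dom} for $F_\nu$ and the points $y_{n,\nu}$. By \eqref{eq:limdom},
\[
\lim\E(w_{\nu,S}-\phi_{\nu,S})^+=0.
\]
Multiply $w_\nu$ by $\min(1,\phi_{\nu,S}/w_{\nu,S})$ for each of the finitely many sets $S$, reading this factor as $1$ where $w_{\nu,S}=0$. The resulting function satisfies \eqref{eq:dom}, and the mass removed tends to zero. The right side of \eqref{eq:mass} tends to $1-\del-R$. So, by \eqref{eq:limmass}, the new function also satisfies \eqref{eq:mass} for all $\nu$ in a set belonging to the ultrafilter. This contradicts the choice of the points $y_{n,\nu}$.
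\end{proof}

\end{document}
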